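\documentclass[11pt]{article}

\usepackage{a4wide,amsmath,amssymb,amsthm}

\def\cc{{\mathbb C}}
\def\zc{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\Ga{\Gamma}
\def\De{\Delta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{thm}{Theorem}
\newtheorem{df}{Definition}

\def\zv{\bfseries\itshape}

\begin{document}

\begin{center}
{\Large \scshape Odd traces and top weight classes\\[1mm] in the middle cohomology of $\M_{g,n}$}
\vskip 7mm
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The moduli space of curves of any genus $g$ with $n\ge5$ marked points has a class of top weight in its middle cohomology. Equivalently, the tropical moduli space $\De_{g,n}$ has non-zero rational homology in its top dimension. For $n\ge8$ the rank is at least $(n-2)!/24$, whatever the genus.

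The classes come from the BV operator on the odd symplectic space of queer matrices. We modify the weight system of this space by marking a face of a ribbon graph, and evaluate it by a computation in $\mathfrak{sl}_2$.

{\em MSC2020:} 14H10, 18G85, 14T20, 58A50

{\em Keywords:} moduli of curves, graph complex, weight system, Batalin-Vilkovisky operator
\end{abstract}

\section{Introduction}

A standard dictionary relates trivalent graphs to the moduli space $\M_{g,n}$ in its middle degree $3g-3+n$ (see M.~Chan, S.~Galatius and S.~Payne \cite{CGP1,CGP2}):

\begin{center}
\begin{tabular}{r|l}
trivalent graph with $n$ legs & pants decomposition\\
edge & Dehn twist\\
order of the edges & orientation of the torus of twists\\
IHX relation & lantern relation\\
weight system & cohomology class of top weight
\end{tabular}
\end{center}

\noindent It does not tell us whether any such class exists. In knot theory, where graphs are oriented by cyclic orders at vertices, a simple Lie algebra supplies weight systems in every genus. Here graphs are oriented by ordering their edges, and that source is not available. As far as I know, there was no $n$ for which a non-zero weight system was known to exist in infinitely many genera.

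We show that five legs suffice for all genera at once. The Lie algebra is replaced by an odd symplectic space of matrices, and the edges act on it by the BV operator. We begin with the statement and with what it says about $\M_{g,n}$; the construction comes afterwards.

\section{Trivalent graphs and the middle cohomology}

Let $g\ge0$, $n\ge3$ and $d=3g-3+n$. Our graphs are connected, and their {\em genus} is the first Betti number. Each half-edge is either a half of an {\em edge}, or it is one of $n$ numbered {\em legs}. A trivalent graph of genus $g$ has $d$ edges. An {\em orientation} is an order of the edges, up to even permutations.

Let $T_{g,n}$ be the complex vector space spanned by isomorphism classes of oriented trivalent graphs of genus $g$ with $n$ legs, with two relations: reversing the orientation changes the sign, and
\begin{equation}\label{ihx}
\Ga_1+\Ga_2+\Ga_3=0
\end{equation}
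whenever the $\Ga_i$ are the three ways of expanding a four-valent vertex to an edge (the new edge is the last one, and the old ones keep their order). A {\em weight system} is a linear function on $T_{g,n}$. Here is our result:

\begin{thm}\label{main}
Let $g\ge0$ be arbitrary.
\begin{enumerate}
\item If $n\ge5$ then $T_{g,n}\ne0$.
\item $T_{g,4}\ne0$, except possibly for $g=6,10,14,\dots$
\item If $n\ge8$ then $\dim T_{g,n}\ge(n-2)!/24$.
\end{enumerate}
\end{thm}

The proof is in Section \ref{last}. To translate the theorem, let $\De_{g,n}$ be the moduli space of stable tropical curves of volume one; its dimension is $d-1$. It is the dual complex of the boundary of $\overline\M_{g,n}$, and its reduced homology is the top weight cohomology of $\M_{g,n}$ \cite[Section 6]{CGP2}. In the top dimension we get
\begin{equation}\label{dict}
T_{g,n}^*\cong\widetilde H_{d-1}(\De_{g,n};\cc)\cong\Gr^W_{2d}H^d(\M_{g,n};\cc).
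\end{equation}
The first isomorphism is read off from the cellular chain complex of \cite{CGP1,CGP2}, which is spanned by oriented stable graphs, the differential being contraction of edges. Namely, a top-dimensional chain $\sum w(\Ga)\,\Ga/|\Aut\Ga|$ is a cycle iff $w$ respects \eqref{ihx} and vanishes on graphs with a loop edge. The second condition follows from the first: apply \eqref{ihx} to the edge next to the loop. The other two terms have a double edge, hence an automorphism reversing the orientation, and so they vanish.

Theorem \ref{main} is thus a statement about each of the spaces \eqref{dict}. It has also a group-theoretic meaning. The Dehn twists along a pants decomposition generate a subgroup $\zc^d$ of the pure mapping class group, and its fundamental class gives an {\em abelian cycle} in $H_d(\M_{g,n};\cc)$. This cycle is a small torus around a maximally degenerate curve. The projection $H^d\to\Gr^W_{2d}H^d$ is given by the residues at these curves \cite{De}, i.e.~by integration over the tori. The abelian cycles therefore span a space of dimension $\dim T_{g,n}$. In particular, {\em every closed oriented surface with at least five punctures has a pants decomposition whose abelian cycle is rationally non-zero.}

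Let us compare this with what was known. For $g=0$ it is classical that the dimension is $(n-2)!$, and for $g=1$ it is $(n-1)!/2$ \cite{CGP2}. For $g=2$, M.~Chan \cite{Ch} showed that the homology of $\De_{2,n}$ sits in the top two degrees, and found its Euler characteristic. Her tables give $T_{2,3}=0$, so the bound in part 1 can't be lowered to 3. I don't know whether it can be lowered to 4. The Euler characteristic of $\De_{g,n}$ is known for all $g$ \cite{CFGP}, but it does not locate the degrees in which the homology lives.

The infinite family of classes found in \cite{CGP1} lies in $H^{4g-6}(\M_g)$, at a distance $g-3$ from the middle degree. In the middle degree itself, the space without legs has been studied by computer, for finitely many genera, by D.~Bar-Natan and B.~McKay \cite{BM} and by S.~Brun and T.~Willwacher \cite{BW,Wi}.

\section{The BV operator on queer matrices}

The matrix calculus of this section is essentially due to S.~Barannikov \cite{Ba}, who used it for ribbon graphs and matrix integrals. We prove what we need, in order to fix the signs.

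Let $R$ be a polynomial superalgebra over $\cc$, with as many even and odd generators as needed. Let
$$Q=\Mat_N(R)\oplus\Mat_N(R)J,$$
where $J$ is odd, $J^2=1$, and $J$ supercommutes with $\Mat_N(R)$ (the parity of a matrix is that of its entries). We write $[\,,]$ for the supercommutator, and call the elements of $R\cdot1$ {\em scalars}. The {\em odd trace} is
$$\tau(U+VJ)=\tr V.$$
It is odd and left $R$-linear, and
$$\tau(XY)=(-1)^{|X||Y|}\tau(YX),\qquad\tau(1)=0.$$
Thus if $A_1,\dots,A_k$ are odd, rotating the word in $\tau(A_1\cdots A_k)$ by one step gives the sign $(-1)^{k-1}$.

By a {\em variable} we mean an odd element $A=\Xi+PJ$, where the entries of $\Xi$ are new odd generators and those of $P$ new even generators. They are Darboux coordinates on an odd symplectic space, whose BV operator is $\sum\partial^2/\partial P_{ij}\partial\Xi_{ji}$. If $B=\Xi'+P'J$ is another variable, we have its polarization
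$$\De_{AB}=\De_{BA}=\sum_{i,j}\frac{\partial^2}{\partial P_{ij}\,\partial\Xi'_{ji}}+\frac{\partial^2}{\partial\Xi_{ij}\,\partial P'_{ji}}.$$
All derivatives are left derivatives. They act on $U+VJ$ through $U$ and $V$; in this way they become superderivations of $Q$ commuting with $\tau$.

\begin{thm}\label{rules}
Let $X,Y,y\in Q$ be independent of $A$ and $B$, with $y$ even. Then
\begin{enumerate}
\item $\De_{AB}\bigl(\tau(AX)\,\tau(BY)\bigr)=\tau(XY)$,
\item $\De_{AB}\,\tau(AXBY)=2\,\tau(X)\,\tau(Y)$,
\item $\De_{AB}F(yA,B)=\De_{AB}F(A,By)$ for any $F\in R$ linear in $A$ and in $B$.
\end{enumerate}
\end{thm}
\begin{proof}
We may suppose that $X=U+VJ$ is homogeneous. Then
$$\tau(AX)=\tr\Xi V+(-1)^{|X|}\tr PU$$
has parity $|X|$, and differentiating we get $\De_{AB}(\tau(AX)B)=U+VJ=X$. Next, let $S=\sum E_{ij}XE_{ji}=\tr U+(\tr V)J$, where $E_{ij}$ are the matrix units. Then
$$\De_{AB}(AXB)=SJ-(-1)^{|X|}JS=2\tr V.$$
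Multiplying these two identities on the right by $Y$ and applying $\tau$ gives 1.~and 2. As for 3., $F$ is a sum of terms $\tau(AX)\tau(BY)c$, with $X$, $Y$ and $c\in R$ independent of $A$ and $B$. For such a term both sides are $\tau(XyY)c$.
\end{proof}

We now let graphs act by these operators, in the manner of M.~Kontsevich \cite{Ko} (see also \cite{MW}). Let $\Ga$ be an oriented trivalent graph. Take a variable $A_h$ for every half-edge $h$; the variables of the legs are $A_1,\dots,A_n$. To a vertex $v$ with variables $A,B,C$ attach the function
$$s_v=\tau(ABC)+\tau(ACB)=\tau(A[B,C]),$$
which is even and symmetric. To an edge $e$ with variables $A,B$ attach $\De_e=\De_{AB}$; applying it will be called {\em contracting} $e$. Set
$$W(\Ga)=\De_{e_1}\cdots\De_{e_d}\prod_v s_v.$$
The operators $\De_e$ anticommute, so $W(\Ga)$ depends on the order of the edges just as an orientation should.

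We shall also allow one distinguished vertex, the {\em hub}, of odd valence $m\ge3$. To the hub we attach the even symmetric function
$$c_m(B_1,\dots,B_m)=\sum_{\kappa\in S_m}\tau(B_{\kappa(1)}\cdots B_{\kappa(m)}),$$
and define $W$ by the same formula. A hub of valence 3 is 3 times an ordinary vertex.

By Theorem \ref{rules}, $W(\Ga)$ is a linear combination of products of traces of words in $A_1,\dots,A_n$, {\em with coefficients independent of $N$}. Its parity is the parity of the number of edges.

\section{Marking a face}

A {\em ribbon structure} on a graph is a permutation $\sigma$ of its half-edges whose cycles are the vertices. Let $\iota$ exchange the two halves of every edge and fix the legs. The {\em faces} are the cycles of $\iota\sigma$. As for $\mathfrak{gl}_N$ \cite{BN}, expanding each $s_v$ into its two terms writes $W(\Ga)$, for a trivalent $\Ga$, as a sum over ribbon structures, a vertex contributing $\tau(A_hA_{\sigma h}A_{\sigma^2h})$.

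More generally, a product of traces in which every variable occurs once defines a permutation $\sigma$ (its cycles are the words), and hence faces. Rules 1.~and 2.~of Theorem \ref{rules} have the following property, as one sees by following $\iota\sigma$ through $A$ and $B$:
\begin{equation}\label{faces}
\mbox{contracting an edge just deletes its two halves from the faces.}
\end{equation}
When a face is deleted completely, we get the factor $\tau(1)=0$. We want to keep the terms where this happens exactly once. (Keeping track of empty faces by a formal parameter is a known device, see A.~Hamilton \cite{Ha}; here we realize it by matrices.)

Let us use matrices of size $N+1$, with rows and columns numbered $0,\dots,N$, but let the variables of the legs have zeros in the row and in the column 0. Take a new odd generator $\beta$ and set
$$y=\beta E_{00}J.$$
It is even, $\tau(y)=\beta$, and $yA_i=A_iy=0$ for every leg $i$. Let $W(\Ga,\sigma,h)$ be the term of $W(\Ga)$ given by a ribbon structure $\sigma$, with $A_h$ replaced by $A_hy$ before the edges are contracted.

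This expression depends only on the face containing $h$. Indeed, replacing $A_h$ by $A_hy$ is the same as replacing $A_{\sigma h}$ by $yA_{\sigma h}$. If $\sigma h$ is a half of an edge, rule 3.~gives $W(\Ga,\sigma,h)=W(\Ga,\sigma,\iota\sigma h)$. If it is a leg, both sides of this equation vanish.

\begin{df}
The {\zv marked weight} of an oriented trivalent graph $\Ga$ is
$$W^\bullet(\Ga)=\sum_\sigma\sum_f W(\Ga,\sigma,h_f),$$
where $\sigma$ runs over the ribbon structures, $f$ over the faces of $\sigma$, and $h_f$ is any half-edge in $f$.
\end{df}

\begin{thm}\label{ws}
Both $W$ and $W^\bullet$ are well defined on $T_{g,n}$.
\end{thm}
\begin{proof}
Only \eqref{ihx} needs checking. Let $\Ga_0$ be the graph with the four-valent vertex. The ribbon structures on $\Ga_1$, $\Ga_2$ and $\Ga_3$ fall into pairs, one for each ribbon structure on $\Ga_0$: the cyclic order $(A,B,C,D)$ comes from the expansions $(AB\,|\,CD)$ and $(BC\,|\,DA)$. Contracting the new edge gives $\tau(ABCD)$ in the first case and $\tau(BCDA)=-\tau(ABCD)$ in the second. This proves the claim for $W$.

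By \eqref{faces}, the faces of either member of a pair correspond to the faces of $\Ga_0$. We can thus use the same half-edges $h_f$ of $\Ga_0$ for both, and the two contributions to $W^\bullet$ cancel face by face.
\end{proof}

The next construction is modelled on the traces of S.~Morita \cite{Mo}; related graphs without legs are studied in \cite{Wi}.

\begin{df}
Let $\Ga$ be an oriented graph with a hub, the half-edges of the hub being $h_1,\dots,h_m$. For $\kappa\in S_m$ replace the hub by a polygon with vertices $v_1,\dots,v_m$, attach $h_{\kappa(i)}$ to $v_i$, and put the new edges $v_1v_2,\dots,v_mv_1$ last, in this order. The {\zv blow-up} $\widetilde\Ga$ is the sum of these $m!$ trivalent graphs.
\end{df}

Blowing up raises the genus by one.

\begin{thm}\label{blow}
If $m\equiv1\pmod4$ then $W^\bullet(\widetilde\Ga)=\pm4\beta\,W(\Ga)$.
\end{thm}
\begin{proof}
Fix the ribbon structure away from the polygon. A ribbon structure on the polygon is a choice of one of its two sides for each $h_i$. Contract $m-1$ edges of the polygon by rule 1.~and the remaining one by rule 2. If $y$ is not inserted in the polygon, the result is
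$$\pm2\,\tau(w_1)\,\tau(w_2),$$
where $w_1$ and $w_2$ are the words formed by the $A_{h_i}$ along the two sides.

Suppose first that both words are non-empty, and let $\rho$ be the permutation of the $h_i$ having them as its cycles. By \eqref{faces}, every face contains a half-edge not belonging to an edge of the polygon, and the partition of such half-edges into faces depends only on $\rho$. We can therefore use the same half-edges $h_f$ for all the terms with a given $\rho$, and add up their contracted polygons before inserting $y$. The sum is a multiple of $\tau(w_1)\tau(w_2)$. Since we sum over all $\kappa$, it is invariant under any relabelling of the $h_i$ commuting with $\rho$. But $m$ is odd, so one of the words has even length, and rotating this word changes the sign. The sum is thus zero.

It remains to consider the terms with all the $h_i$ on one side. The other side is then a face. If we mark any other face, we get the factor $\tau(1)=0$. If we mark this one, the polygon contracts to $\pm2\,\tau(y)\,\tau(w)$, where $w$ is the word of all the $A_{h_i}$. For a fixed side the sign does not depend on $\kappa$, and summing over $\kappa$ we get $\pm2\beta c_m$. The reflection $v_i\mapsto v_{m+1-i}$ identifies the terms of one side with those of the other. It acts on the edges by $(m-1)/2$ transpositions, which is an even number, so the two sides contribute equally.

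The polygon has thus been replaced by $\pm4\beta c_m$. Summing over the ribbon structures at the other vertices and contracting the other edges, we get $\pm4\beta W(\Ga)$, computed with matrices of size $N+1$. As we noticed, the size does not matter.
\end{proof}

\section{Trivalent graphs and the middle cohomology II}\label{last}

We now need graphs of large genus, with few legs, on which $W$ can be computed. Let $m\ge3$ be odd, $k=1$ or $2$, and $r=m-k$. The {\em fan} $F_{m,k}$ consists of a path of $r$ trivalent vertices, each of them joined by an edge to a hub of valence $m$. There is a leg at either end of the path, with variables $A$ and $B$, and there are $k$ legs at the hub, with variables $Z$ (or $Z_1,Z_2$). The fan has $2r-1$ edges and genus $r-1$. For example, $F_{3,1}$ is the triangle with three legs.

Let $u_1,u_2,u_3$ be the Pauli matrices, so that $u_a^2=1$ and $u_1u_2=-u_2u_1=iu_3$ (and cyclically), and let $\alpha$ be an odd generator.

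\begin{thm}\label{fan}
\begin{enumerate}
\item For every $N$,
\begin{equation}\label{gadget}
W(F_{m,1})=a\,\tau(Z)\tau(AB)+b\,\tau(A)\tau(BZ)+c\,\tau(B)\tau(ZA),
\end{equation}
where $a,b,c$ are numbers depending only on $m$, and $a\ne0$.
\item For $N=2$, $W(F_{m,2})$ is non-zero at $A=\alpha u_1$, $B=u_2J$, $Z_1=J$, $Z_2=u_3J$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $N=2$, $A=\alpha H$ and $B=H'J$, where $H,H'\in\mathfrak{sl}_2(\cc)$. By rule 1., contracting the path gives
\begin{equation}\label{path}
\pm\tau\bigl([\dots[[A,C_1],C_2]\dots,C_r]\,B\bigr),
\end{equation}
where $C_i=\Xi_i+P_iJ$ are the variables facing the hub. Split each $\Xi_i$ and $P_i$ into its scalar and traceless parts. The operator of the corresponding edge splits into four terms, and we claim that three of them give zero.

The scalar part of $\Xi_i$ supercommutes with everything, so it does not occur in \eqref{path}. The scalar part of $P_i$ is contracted with the derivative of $c_m$ in the direction of an odd scalar $\varepsilon$. This derivative vanishes: $c_m$ is the polarization of $\tau(C^m)$, we have $(C+\varepsilon)^m=C^m+\varepsilon C^{m-1}$, and $\tau(C^{m-1})=0$ because $m-1$ is even.

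We may thus take all $\Xi_i$ and $P_i$ traceless. For $u,v\in\mathfrak{sl}_2(\cc)$ we have $[u,vJ]=[u,v]J$, while $[uJ,vJ]=uv+vu$ is a scalar. Hence every term of the iterated bracket in \eqref{path} that contains some $P_i$ is either a scalar or lies in $\Mat_2(R)J$. Both kinds are killed by $X\mapsto\tau(XH'J)$. This proves the claim.

What is left of \eqref{path} is $\pm\alpha\sum\xi_1^{a_1}\cdots\xi_r^{a_r}\tr\bigl([\dots[H,u_{a_1}]\dots,u_{a_r}]H'\bigr)$, where $\Xi_i=\sum_a\xi_i^au_a$. The value of $W(F_{m,k})$ is therefore a non-zero multiple of
$$\alpha\sum_{a_1,\dots,a_r}c_m(u_{a_1}J,\dots,u_{a_r}J,Z_\bullet)\,\tr\bigl([\dots[H,u_{a_1}]\dots,u_{a_r}]H'\bigr),$$
where $Z_\bullet$ stands for the legs of the hub. The first factor is symmetric in the $a_i$. Up to a non-zero constant the sum is thus $\langle p,q\rangle$, where
$$p(x)=c_m(xJ,\dots,xJ,Z_\bullet)/m!,\qquad q(x)=\tr\bigl(H'\,(\ad x)^rH\bigr)$$
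are polynomials in $x=x_1u_1+x_2u_2+x_3u_3$, and $\langle\,,\rangle$ is a bilinear form for which monomials are orthogonal and have positive squares.

Let $|x|^2=x_1^2+x_2^2+x_3^2$, so that $x^2=|x|^2$ and $(\ad x)^3=4|x|^2\ad x$. For $k=1$ take $Z=J$ and $H=H'=u_3$. Then
$$p=\tr x^{m-1}=2|x|^{m-1},\qquad q=2^m|x|^{m-3}(x_1^2+x_2^2).$$
Both have non-negative coefficients and contain $x_1^{m-1}$, so $\langle p,q\rangle>0$. For $k=2$, with the values given in the theorem,
$$p=\tr(u_3x^{m-2})=2|x|^{m-3}x_3,\qquad q=2^{m-1}i\,|x|^{m-3}x_3,$$
and again $\langle p,q\rangle\ne0$. This proves 2.

Finally, $W(F_{m,1})$ is odd. Of the six products of traces in $Z,A,B$, the odd ones are the three in \eqref{gadget}, so $W(F_{m,1})$ has this form. We have just seen that it is non-zero at a point where $\tau(A)=\tau(B)=0$; hence $a\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first choose a string of $j$ fans of type $F_{m,1}$, the leg $B$ of each being joined to the leg $A$ of the next. If $g\le3$, we take $j=g$ triangles, with ordinary vertices. If $g\ge4$, we write $g=4l+j-1$ with $l\ge1$ and $1\le j\le4$, and take one fan $F_{4l+1,1}$ and $j-1$ triangles.

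Suppose that $n\ge j+2$ and take $N=n$. Let $I\subset\{1,\dots,n\}$ have $j$ elements. Let $\omega=(\omega_1,\dots,\omega_{n-j})$ be an ordering of the complement of $I$ which starts with its smallest element and ends with its largest. Let $K_\omega$ be the comb-shaped trivalent tree with the legs in this order, so that
$$W(K_\omega)=\pm\tau\bigl([\dots[A_{\omega_1},A_{\omega_2}]\dots,A_{\omega_{n-j-1}}]\,A_{\omega_{n-j}}\bigr)$$
(for $n-j=2$ it is a line with no vertex, and the formula is understood as a definition). Insert our string into $K_\omega$: into an edge if $n-j\ge4$, and otherwise into a leg or into the line. Number the legs $Z$ of the string by $I$, and call the result $\Ga_{I,\omega}$. We claim that
\begin{equation}\label{product}
W(\Ga_{I,\omega})=\lambda\,W(K_\omega)\prod_{i\in I}\tau(A_i),\qquad\lambda\in\cc\setminus\{0\}.
\end{equation}
This holds identically if $n-j\ge4$, and in any case at the points where $\tau(A_i)=0$ for all $i\notin I$.

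Indeed, cutting $K_\omega$ at the place of insertion we have $W(K_\omega)=\pm\tau(XY)$, where each of $X$ and $Y$ is an iterated bracket or the variable of a leg. Under our assumptions $\tau(X)=\tau(Y)=0$. By rule 1., attaching the first fan substitutes $X$ for $A$ in \eqref{gadget}, up to the signs of the three terms. The middle term vanishes, and the result is $\tau(BX')$, where
$$X'=\pm a\,\tau(Z)X+\mbox{a scalar}.$$
Again $\tau(X')=0$, so we can go on along the string. At the end the scalar drops out, since $\tau(Y)=0$. As each $a$ is non-zero, we get \eqref{product}.

Now let $\rho$ be the permutation fixing $I$ and having $\omega$ as a cycle. Consider the point $A_i=\varepsilon_iE_{i\rho(i)}$, where $\varepsilon_i=J$ for $i\in I\cup\{\omega_1\}$ and the other $\varepsilon_i$ are distinct odd generators. At this point $\tau(A_i)$ is 1 for $i\in I$ and 0 otherwise. The trace of a word containing each $A_i$, $i\notin I$, once is non-zero iff its cyclic order is $\omega$. In the expansion of the iterated bracket of any comb $K_{\omega'}$, the only word starting with $A_{\omega'_1}$ is the one in the order $\omega'$. It follows that $W(\Ga_{I,\omega})$ is non-zero at our point, and that for $n\ge j+4$ all the other $W(\Ga_{I',\omega'})$ vanish there.

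For $g\le3$ the graphs $\Ga_{I,\omega}$ are trivalent of genus $g$. For $g\ge4$ their blow-ups have genus $(4l-1)+(j-1)+1=g$, and $W^\bullet(\widetilde\Ga_{I,\omega})=\pm4\beta W(\Ga_{I,\omega})$ by Theorem \ref{blow}. In either case Theorem \ref{ws} shows that $T_{g,n}\ne0$ for $n\ge j+2$, and that for $n\ge j+4$
$$\dim T_{g,n}\ge\binom nj(n-j-2)!\ge\frac{(n-2)!}{j!}.$$
Since $j\le4$, this proves part 3. It also proves parts 1 and 2, except when $g\equiv3\pmod4$ and $n=4$ or $5$.

In these remaining cases let $m=g+2$ and $N=2$. The blow-up of $F_{m,2}$ has genus $g$ and four legs, and it is non-zero in $T_{g,4}$ by Theorems \ref{ws}, \ref{blow} and \ref{fan}. To get five legs, give $B$, $Z_1$ and $Z_2$ the values from Theorem \ref{fan} and write $W(F_{m,2})=\tau(AX)$; we know that $\tau(u_1X)\ne0$. Attach a trivalent vertex to the leg $A$, and give its two legs the values $\alpha'u_2$ and $\alpha''u_3$, with new odd generators $\alpha'$ and $\alpha''$. By rule 1., the value of $W$ becomes
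$$\pm\tau\bigl([\alpha'u_2,\alpha''u_3]X\bigr)=\pm2i\,\alpha'\alpha''\,\tau(u_1X)\ne0.$$
The blow-up of this graph is therefore a non-zero element of $T_{g,5}$.
\end{proof}

\end{document}
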